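\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\title{The Yang--Mills Dirichlet Problem at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\begin{abstract}
We solve the Dirichlet problem at infinity for the Yang--Mills equations on asymptotically hyperbolic manifolds of dimension $n\ge5$, with no smallness assumption on the data. For a compact simply connected gauge group, every smooth connection on every bundle over the conformal boundary is the boundary value of a locally energy-minimizing Yang--Mills connection, smooth away from a compact set of codimension at least five. Singularities are unavoidable in general. Witten predicted existence for data near the trivial connection, and Usula proved it near nondegenerate solutions. We adapt Berchenko-Kogan's Yang--Mills replacement to this setting. Its convexity inequality, with Hardy's inequality in place of the Coulomb gauge estimate, makes a renormalized energy coercive. In the interior, we carry out replacement on balls of arbitrarily large energy, and find that the energy of a minimizer on a compact set is bounded independently of the boundary data.
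\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Yang--Mills equations on manifolds such as hyperbolic space, with boundary values prescribed at infinity. For minimal submanifolds, the corresponding problem was solved by Anderson \cite{And}, and for harmonic maps it was studied by Li and Tam \cite{LT}. In gauge theory, we are given an asymptotically hyperbolic manifold $X$ of dimension $n$, a principal $G$-bundle $P$ over its conformal boundary $Y$, and a connection $\eta$ on $P$. We look for a Yang--Mills connection $A$ on $X$ that tends to $\eta$. Our main result, Theorem \ref{main}, provides one for every $P$ and every smooth $\eta$, when $n\ge5$ and $G$ is compact and simply connected. The connection $A$ is smooth away from a compact set $\Sigma\subset X$ of dimension at most $n-5$, it is continuous up to $Y$, and it minimizes energy on compact sets. We cannot ask for $\Sigma$ to be empty, since $P$ need not extend over $X$.

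The problem comes from Witten's formulation of holography \cite{Wit}, where existence is predicted for data near the trivial connection. Usula \cite{Usu} confirmed this prediction, and showed more generally that a nondegenerate solution persists under small changes of its boundary value. Formal expansions and the renormalized energy of solutions have been studied by Gover, Latini, Waldron, and Zhang \cite{GLWZ}. When $n=4$, conformal invariance reduces the problem to one on a compact manifold, of the kind solved by Marini \cite{Mar}. For $n\ge5$, we know of no earlier existence theorem for general data. There are two obstacles. The energy of every competitor is infinite unless $\eta$ is flat, and the dimension is supercritical, so that Uhlenbeck's compactness theorem does not apply.

We approach both obstacles through Yang--Mills replacement, which Berchenko-Kogan \cite{BK} developed in dimension four following the harmonic replacement of Colding and Minicozzi \cite{CM}. Its central estimate is a convexity inequality \cite[Proposition 3.4]{BK}. One expands the energy of $A+b$ about a solution $A$ of small curvature. The only term of indefinite sign is $\ip{F_A}{b\wedge b}$, and one absorbs it by choosing a gauge in which the change in curvature controls $b$. In \cite{BK}, the region is a small ball and the gauge is the Coulomb gauge. We use a collar of infinity instead. There, every smooth $\eta$ has small curvature in the hyperbolic metric, and in the gauge with no normal component the required control of $b$ is Hardy's inequality. The competitor need not be small in any sense. This gives a coercive renormalized energy in Proposition \ref{coercive}, and a localized version gives the boundary regularity in Proposition \ref{boundary}. Energies measured relative to an approximate solution have also been used for expanding solitons; see \cite{Der}.

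In the interior, we follow the other half of \cite{BK}. We fix a gauge on a ball and replace the connection there, working in a class where only the curvature, and not the full derivative, is square integrable. Since our data are large, we must do so without assuming small energy. The outcome is Theorem \ref{universal}, which bounds the energy of a minimizer on a ball by a constant depending only on $n$ and $G$. This bound fails for $U(1)$. It is the analog of a theorem of Hardt, Kinderlehrer, and Lin \cite{HKL} on minimizing maps into simply connected targets, and our gauge fixing is an equivariant form of the projection argument of Hardt and Lin \cite{HL}. Gauges controlled by large energy were constructed in dimension four for $SU(2)$ by Petrache and Rivi\`ere \cite{PR14} and by Wang \cite{Wan}.

We also need interior regularity for minimizers. Petrache and Rivi\`ere introduced weak connections for this purpose, proved that minimizers on the Euclidean five-ball have isolated singularities \cite{PR17}, and proved a closure theorem in all dimensions \cite{PR18}. Small-energy regularity for stationary connections is due to Meyer and Rivi\`ere \cite{MR} and Tao and Tian \cite{TT} under additional hypotheses, and to Caniato and Rivi\`ere \cite{CR} for weak connections in dimension five. These statements do not cover our setting, so we derive what we need from Theorem \ref{universal}, along the lines of Schoen and Uhlenbeck \cite{SU}. We do not address uniqueness, or whether a smooth solution exists when $P$ does extend.

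Section \ref{prelim} collects preliminaries. Section \ref{interior} treats replacement on a ball and its consequences. In Section \ref{infinity} we solve the problem at infinity, and we state the main results at its end. The gauge fixing results are proved last, in Section \ref{gauge}.

\section{Preliminaries}\label{prelim}

We review weak connections in Section \ref{weak} and the geometry near infinity in Section \ref{ah}. Throughout, $n\ge5$ and $G\subset U(N)$ is compact, connected, and simply connected. In particular, $\pi_i(G)=0$ for $i\le2$.

\subsection{Weak connections}\label{weak}

\begin{definition}
A \emph{weak connection} on a manifold is a $\mathfrak g$-valued one-form $a\in L^2_\loc$ whose distributional curvature $F_a=da+a\wedge a$ is in $L^2_\loc$. A \emph{gauge transformation} is a $G$-valued map $u\in W^{1,2}_\loc$, acting by $a^u=u^{-1}au+u^{-1}du$. We write $E(a;K)=\int_K|F_a|^2$. We call $a$ \emph{minimizing} if $E(a;K)\le E(c;K)$ for every weak connection $c$ that agrees with $a$ outside a compact set $K$. A point is \emph{regular} if $a$ is gauge equivalent near it to a smooth form. The other points form the \emph{singular set} $\Sigma$.
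\end{definition}

This is the definition of \cite{PR17,PR18} without their slicing condition. Weak connections on a smooth bundle are defined using local trivializations.

We will use the following consequences of mollification. The mollifications of $a$ converge in $L^2_\loc$, and their curvatures converge in $L^1_\loc$. The rule $d(\varphi\omega)=d\varphi\wedge\omega+\varphi\,d\omega$ holds when $\varphi\in W^{1,2}\cap L^\infty$, $\omega\in L^2$, and $d\omega\in L^1$. Hence $F_{a^u}=u^{-1}F_au$, and for scalar $\varphi$,
\begin{equation}\label{path}
F_{\varphi a}=\varphi F_a+d\varphi\wedge a-\varphi(1-\varphi)\,a\wedge a.
\end{equation}
The Bianchi identity $d_aF_a=0$ holds if $a\in L^3_\loc$, or if $a$ is gauge equivalent to a smooth form. A minimizing connection satisfies $d_a^*F_a=0$ in distributions, in every gauge.

\begin{lemma}\label{temporal}
Let $a$ be a weak connection on $(0,y_0)\times Y$ with $a(\partial_y)=0$ for $y<y_1$. There is a gauge transformation $u$, equal to $1$ for $y<y_1$, with $a^u(\partial_y)=0$ everywhere.
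\end{lemma}
\begin{proof}
Solve $\partial_yu=-a(\partial_y)u$ on almost every line, with $u=1$ for small $y$. If $a$ is smooth, then $\partial_ya^u=u^{-1}(\iota_{\partial_y}F_a)u$, so $a^u$ is obtained by integrating this expression from a level $y'<y_1$. Apply this to the mollifications of $a$. For suitable $y'$, the gauge transformations and the transformed connections converge in $L^1_\loc$, so the formula for $a^u$ persists. It shows that $a^u\in L^2_\loc$, and then $du=ua^u-au\in L^2_\loc$.
\end{proof}

\begin{lemma}\label{elliptic}
Let metrics $\gamma_i$ on a ball converge uniformly to a smooth metric. If forms $f_i$ are bounded in $L^2$, and $df_i$ and $d{*_{\gamma_i}}f_i$ are bounded in $L^1$, then the $f_i$ are precompact in $L^1_\loc$.
\end{lemma}
\begin{proof}
For the limit metric, $(d+d^*)f_i$ is the sum of a sequence bounded in $L^1$ and a sequence tending to zero in $W^{-1,2}$. A parametrix for $d+d^*$ is compact from $L^1$ to $L^1_\loc$ and bounded from $W^{-1,2}$ to $L^2_\loc$.
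\end{proof}

The next lemma is the construction of \cite[Lemma 6.1]{HL}, applied to a bundle.

\begin{lemma}\label{section}
A smooth principal $G$-bundle over a closed manifold has a locally Lipschitz section $\sigma$, defined away from a finite complex $Z$ of codimension at least four, with $|\nabla\sigma|\le C/d_Z$. Here $d_Z=\min(1,\dist(\cdot,Z))$, so that $1/d_Z\in L^p$ for all $p<4$.
\end{lemma}
\begin{proof}
Triangulate the base. Since $G$ is $2$-connected, there is a Lipschitz section over the $3$-skeleton. Extend it over the other simplices in order of dimension, making it constant along rays from the barycenter in a trivialization over the simplex. The result is defined away from the dual skeleton $Z$. Each of the successive radial projections, composed with the preceding ones, has gradient at most $C/d_Z$.
\end{proof}

\subsection{Asymptotically hyperbolic manifolds}\label{ah}

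Let $\bar X$ be a compact $n$-manifold with interior $X$ and boundary $Y$. A metric $g$ on $X$ is \emph{asymptotically hyperbolic} if, on a collar $U=\{0<y<y_0\}$,
\[
g=y^{-2}\bar g,\qquad \bar g=dy^2+h_y,
\]
where $h_y$ is a family of metrics on $Y$, smooth up to $y=0$. This is the usual normal form \cite{GL}. On $X$, norms and integrals use $g$ unless we say otherwise. We fix $P\to Y$ and $\eta$, and pull them back to $U$. A form is \emph{tangential} if it has no $dy$ component. For $p\in Y$, let $Q_r(p)=\{(x,y):\dist(x,p)<r,\ 0<y<r\}$.

\begin{lemma}\label{hardy}
Let $b\in L^2(U)$ be a tangential one-form, and let $f$ be a two-form with $\iota_{\partial_y}f=\partial_yb$. Let $\chi\ge0$ be bounded and nonincreasing in $y$, and let $k\in\{0,1\}$. Then
\[
\int_U\chi y^k|b|^2\le C\int_U\chi y^k|f|^2,
\]
with a constant that does not grow as $y_0$ decreases.
\end{lemma}
\begin{proof}
Measure norms with $h_0$. On almost every line, $\int y^{2-n}|b|^2\,dy$ is finite, so $y^{3-n}|b|^2\to0$ along some sequence $y\to0$. Integrating by parts and using the Cauchy--Schwarz inequality gives
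\[
\int_0^ty^{k+2-n}|b|^2\,dy\le\frac4{(n-3-k)^2}\int_0^ty^{k+4-n}|\partial_yb|^2\,dy.
\]
On each line, $\chi$ is a superposition of indicator functions of intervals $(0,t)$. The weights $y^{2-n}$ and $y^{4-n}$ convert these norms to those of $g$, up to bounded factors.
\end{proof}

We also need the beginning of the formal expansion of a solution; compare \cite{GLWZ}.

\begin{lemma}\label{formal}
There is a connection $A_0=\eta+O(y^2)$, smooth up to $y=0$ and with no $dy$ component, whose curvature $F_0$ satisfies $|F_0|\le Cy^2$, and such that the tangential part $J$ of $d_{A_0}^*F_0$ satisfies $|J|\le Cy^{n-2}$. In particular, $J\in L^2(U)$ and $\int_{Q_r(p)}|J|^2\le Cr^{2n-4}$.
\end{lemma}
\begin{proof}
View a connection with no $dy$ component as a path $A(y)$ of connections on $Y$. Then
\[
y^{-2}J=-A''+(n-4)y^{-1}A'+L_yA'+d_{A(y)}^{*}F_{A(y)},
\]
where $L_y$ is a smooth endomorphism and the last term is computed on $(Y,h_y)$. The right side is smooth if $A=\eta+O(y^2)$. Adding $y^jb_j$ to $A$ changes it by $j(n-3-j)y^{j-2}b_j+O(y^{j-1})$. Starting from $\eta$ and choosing $b_2,\dots,b_{n-4}$ in turn, we make it $O(y^{n-5})$. Finally, $|J|=y|J|_{\bar g}$ and $|F_0|=y^2|F_0|_{\bar g}$.
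\end{proof}

\section{Replacement on a ball}\label{interior}

In Section \ref{largeenergy}, we replace a weak connection of arbitrary energy by a flat one on a ball, and deduce a bound for minimizers. In Section \ref{regularity}, we use this bound to prove interior regularity. We work on balls $B_r\subset\R^n$, with a smooth metric lying between one half and twice the Euclidean metric. Here and in Section \ref{gauge}, the constants in $\lesssim$ depend only on $n$ and $G$.

We use two results that we prove in Section \ref{gauge}. In the first, $\rho$ should be thought of as a length scale on which the new connection form is under control.

\begin{theorem}\label{fixing}
There are $\kappa_0,\varepsilon_1>0$ for which the following holds. Let $a$ be a weak connection on $B_5$ with $\Lambda=E(a;B_5)<\infty$. On $B_1$, there is a gauge equivalent form $\alpha$ and a function $\rho\in W^{1,2}$ with $0<\rho\le1$ almost everywhere, such that, writing $m=|\alpha|+(1+|\nabla\rho|)/\rho$:
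\begin{enumerate}
\item $\int\rho^{1/2}|\alpha|^4+\int_{\{\rho<\kappa_0\}}\rho^{1/2}m^4\lesssim\Lambda$.
\item $\int|\alpha|^2\lesssim\Lambda$, and $\int|\alpha|^2\le\theta\Lambda+C_\theta\min(1,\|F_a\|^2_{L^1(B_5)})$ for every $\theta>0$.
\item $\int|\alpha|^3\lesssim1+\Lambda$.
\item $|\alpha|\lesssim W$ where $W\le\varepsilon_1$. Here $W(x)=\sum_{j\ge0}2^{j(n-1)}\int_{B_{2^{2-j}}(x)}|F_a|$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{closure}
Let $a_i$ be weak connections on a manifold whose energies are bounded on each compact set. After applying gauge transformations and passing to a subsequence, there is a weak connection $a$ with $a_i\rightharpoonup a$ in $L^3_\loc$ and $F_{a_i}\rightharpoonup F_a$ in $L^2_\loc$.
\end{proposition}

\subsection{Replacement at large energy}\label{largeenergy}

We join $\alpha$ to the trivial connection along the linear path, across a layer whose thickness is at most $\rho$.

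\begin{proposition}\label{replace}
In the setting of Theorem \ref{fixing}, let $0<\kappa\le\min(\kappa_0,\frac18)$. There is a weak connection $c$ that equals $a$ outside $B_{7/8}$, is flat on $B_{1/2}$, and satisfies
\[
E(c;B_1)\le E(a;B_1\setminus B_{1/2})+C\kappa^{1/2}\Lambda+C\kappa^{-1}\int_{B_1}|\alpha|^2.
\]
\end{proposition}
\begin{proof}
Let $\rho_\kappa=\min(\rho,\kappa)$ and $\Theta(t)=\max(0,\min(t,1))$. For $\tau\in[\frac12,\frac34]$, set
\[
\varphi_\tau=\Theta\big((|x|-\tau)/\rho_\kappa\big),\qquad S_\tau=\{\tau<|x|<\tau+\rho_\kappa(x)\}.
\]
On $S_\tau$ we have $|d\varphi_\tau|\le(1+|\nabla\rho_\kappa|)/\rho_\kappa$, and elsewhere $\varphi_\tau$ is $0$ or $1$. A given point $x$ lies in $S_\tau$ for a set of $\tau$ of measure at most $\rho_\kappa(x)$. Hence
\[
\int d\tau\int|d\varphi_\tau|^2\le\int\frac{(1+|\nabla\rho_\kappa|)^2}{\rho_\kappa}\le\frac{|B_1|}\kappa+\int_{\{\rho<\kappa\}}\rho m^2<\infty.
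\]
The same bound holds uniformly with $\max(\rho_\kappa,t)$ in place of $\rho_\kappa$. Letting $t\to0$ justifies the computation and shows that $\varphi_\tau\in W^{1,2}$ for almost every $\tau$.

By \eqref{path},
\[
E(\varphi_\tau\alpha;B_1)\le E(a;B_1\setminus B_{1/2})+C\int_{S_\tau}\big(|F_\alpha|^2+|\alpha|^4+|d\varphi_\tau|^2|\alpha|^2\big).
\]
The integral over $\tau$ of the last integral is at most
\[
\int\rho_\kappa|F_\alpha|^2+\int\rho_\kappa|\alpha|^4+\kappa^{-1}\int_{\{\rho\ge\kappa\}}|\alpha|^2+\int_{\{\rho<\kappa\}}\rho m^4.
\]
Since $\rho_\kappa\le\kappa^{1/2}\rho^{1/2}$, Theorem \ref{fixing}(1) bounds all but the third term by $C\kappa^{1/2}\Lambda$. Choose $\tau$ for which the error is at most twice its mean. Undo the gauge transformation, and extend by $a$.
\end{proof}

\begin{theorem}\label{universal}
Every minimizing weak connection on $B_1$ satisfies
\[
E(a;B_{1/2})\lesssim\min\big(1,\|F_a\|_{L^1(B_1)}^2\big).
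\]
\end{theorem}
\begin{proof}
First let $a$ be minimizing on $B_5$. Compare it with the connection in Proposition \ref{replace}. Choosing $\kappa$ small and then using Theorem \ref{fixing}(2), we find that for every $\theta>0$,
\begin{equation}\label{hybrid}
E(a;B_{1/2})\le\theta E(a;B_5)+C_\theta\min\big(1,\|F_a\|^2_{L^1(B_5)}\big).
\end{equation}

Now let $a$ be minimizing on $B_1$, and let $M=\min(1,\|F_a\|^2_{L^1(B_1)})$. For $R<1$, let $K$ be the supremum of $r^nE(a;B_r(x))$ over the balls with $B_{2r}(x)\subset B_R$. It is finite. Cover such a ball $B_r(x)$ by $C(n)$ balls $B_{r/40}(z)$ with $z\in B_r(x)$. Rescaling \eqref{hybrid} gives
\[
r^nE(a;B_{r/40}(z))\le\theta r^nE(a;B_{r/4}(z))+C_\theta'r^{2n-4}\min\big(1,r^{4-2n}\|F_a\|_{L^1(B_1)}^2\big)\le4^n\theta K+C_\theta'M.
\]
Summing over the cover and fixing $\theta$ small, we obtain $K\lesssim M$. Let $R\to1$.
\end{proof}

In particular, on every ball in its domain a minimizer satisfies the reverse H\"older inequality
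\begin{equation}\label{reverse}
\big(\avg_{B_r(x)}|F_a|^2\big)^{1/2}\lesssim\avg_{B_{2r}(x)}|F_a|.
\end{equation}
Gehring's lemma \cite[Chapter V]{Gia} states that such an inequality implies a local bound on the $L^q$ norm by the $L^2$ norm, for some $q>2$ depending only on the constant and on $n$. Thus minimizers have uniformly bounded curvature in $L^q_\loc$.

\subsection{Interior regularity}\label{regularity}

\begin{proposition}\label{epsreg}
There is an $\varepsilon_0>0$ such that the following holds. Let $a$ be minimizing on $B_1$ for a metric within $\varepsilon_0$ of the Euclidean metric in $C^3$, and let $E(a;B_1)\le\varepsilon_0$. Then every point of $B_{1/2}$ is regular, and $\sup_{B_{1/8}}|F_a|\lesssim E(a;B_1)^{1/2}$.
\end{proposition}
\begin{proof}
Consider minimizers $a_i$ on $B_5$ whose energies $\Lambda_i>0$ tend to zero and whose metrics tend to the Euclidean metric. Let $\alpha_i$ be given by Theorem \ref{fixing}, and let $f_i=\Lambda_i^{-1/2}F_{\alpha_i}$. We have $\alpha_i\in L^3$ and $\alpha_i\to0$ in $L^2$. The Bianchi and Yang--Mills equations therefore show that $df_i$ and $d{*}f_i$ tend to zero in $L^1(B_1)$. By Lemma \ref{elliptic}, a subsequence converges in $L^1_\loc$ to a harmonic form $f$ with $\|f\|_{L^2}\le1$. Hence \eqref{reverse} gives $\limsup\Lambda_i^{-1}E(a_i;B_t)\lesssim t^n$ for small $t$.

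It follows that there is a fixed $t\in(0,1)$ such that $E(a;B_{5t})\le t^{n-1}E(a;B_5)$ whenever the energy is small and the metric is nearly Euclidean. These hypotheses persist after rescaling. Iterating at each point, we find that in the setting of the proposition, $E(a;B_r(x))\lesssim\varepsilon_0r^{n-1}$ for $x\in B_{3/4}$ and $r\le\frac14$.

Rescale a small ball about a point of $B_{1/2}$ to $B_5$. The function $W$ of Theorem \ref{fixing} is then uniformly small, so $\alpha$ is small in $L^\infty$. Fix $p>2n$. The map $(\xi,\alpha)\mapsto d^*(\alpha^{\exp\xi})$ is smooth from $W^{1,p}_0\times L^p$ to $W^{-1,p}$, and its derivative in $\xi$ at the origin is the Dirichlet Laplacian. The implicit function theorem provides a gauge with $\alpha\in L^p$ and $d^*\alpha=0$. In this gauge,
\[
|(d+d^*)F_\alpha|\lesssim|\alpha||F_\alpha|,\qquad(d+d^*)\alpha=F_\alpha-\alpha\wedge\alpha.
\]
Iterating $L^q$ estimates for the first system shows that $F_\alpha$ is locally bounded. The second then shows that $\alpha$ is H\"older continuous, and Schauder estimates give smoothness.

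The last claim is now the estimate of Uhlenbeck and Nakajima \cite{Nak}: for a smooth Yang--Mills connection of sufficiently small energy on a ball, the $L^2$ norm of the curvature bounds its supremum on the ball of one quarter the radius.
\end{proof}

\begin{proposition}\label{dimension}
The singular set of a minimizing weak connection on a Riemannian $n$-manifold is closed and has Hausdorff dimension at most $n-5$. If $n=5$, it is discrete.
\end{proposition}
\begin{proof}
In coordinates, let $e=|F_a|^2$ and $S_{jk}=\sum_l\ip{F_{jl}}{F_{kl}}$. Pulling $a$ back by flows shows that it is stationary. For the Euclidean metric this means that
\begin{equation}\label{stationary}
\int e\operatorname{div}\xi-2S_{jk}\partial_j\xi^k=0
\end{equation}
for compactly supported vector fields $\xi$. Price's monotonicity formula \cite{Pri} uses only stationarity. It states that $r^{4-n}\int_{B_r}e$ is nondecreasing, up to a factor $\exp(Cr)$ for a general metric. In the Euclidean case its derivative is $2r^{4-n}\int_{\partial B_r}S(\nu,\nu)$, where $\nu$ is the unit normal.

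Consider minimizers on balls exhausting $\R^n$, for metrics tending smoothly to the Euclidean metric. On each fixed ball, Theorems \ref{universal} and \ref{fixing} give gauges that are bounded in $L^3$. Lemma \ref{elliptic} then makes the curvatures precompact in $L^1_\loc$. They are bounded in $L^q_\loc$ with $q>2$, so they are precompact in $L^2_\loc$. Thus a subsequence of $(e,S)$ converges in $L^1_\loc$.

Let $\mathcal T$ be the set of such limits. It is compact, it is invariant under translations and rescalings, and its elements satisfy \eqref{stationary}. Define the singular set of an element of $\mathcal T$ to consist of the points $x$ with $r^{4-n}\int_{B_r(x)}e\ge\varepsilon_0$ for all $r$. By Proposition \ref{epsreg}, limits of singular points are singular.

For any blow-up of $a$ or of an element of $\mathcal T$ at a point, monotonicity shows that $r^{4-n}\int_{B_r}e$ is constant. Since $S\ge0$, it follows that $S_{jk}x^k=0$. Taking $\xi=\varphi(x)x$ in \eqref{stationary}, we see that $e$ is homogeneous of degree $-4$.

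We can now apply Federer's dimension reduction \cite[Appendix A]{Sim}. If $\mathcal H^s(\Sigma)>0$, then repeated blow-ups at points of positive density give a nonzero homogeneous element of $\mathcal T$ for which $e$ is invariant along a subspace of dimension at least $s$. If $s>n-5$, then $e$ is a nonzero function of at most four variables, homogeneous of degree $-4$. This is impossible, because $e$ is locally integrable. If $n=5$ and singular points accumulate, then some blow-up has a singular ray, and we reach the same contradiction.
\end{proof}

\section{The problem at infinity}\label{infinity}

In Section \ref{convexity}, we define the renormalized energy and prove that it is coercive. We minimize it in Section \ref{existence}, and we show in Section \ref{decay} that the minimizer attains its boundary value uniformly. Section \ref{results} contains the main results. In this section, constants may depend on $X$ and $\eta$.

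\subsection{Convexity near infinity}\label{convexity}

Fix $A_0$ as in Lemma \ref{formal}. Fix also a smooth function $\chi(y)$ with values in $[0,1]$, equal to $1$ near $y=0$ and to $0$ for $y\ge3y_0/4$.

\begin{definition}
Let $\mathcal A_\eta$ consist of the weak connections $a$ on $X$, together with a $W^{1,2}_\loc$ section $\sigma$ of $P$ over $U$, such that $a=\sigma^*(A_0+b)$ on $U$. We require that $b$ be tangential, and that both $b$ and
\[
f=F_{A_0+b}-F_0=d_{A_0}b+b\wedge b
\]
lie in $L^2(U)$. The \emph{renormalized energy} is
\[
\mathcal E(a)=\int_X(1-\chi)|F_a|^2+\int_U\Big(\chi|f|^2+2\chi\ip{F_0}{b\wedge b}+2\ip{d_{A_0}^*(\chi F_0)}b\Big).
\]
\end{definition}

Because $b$ is tangential, only the tangential part of $d_{A_0}^*(\chi F_0)$ enters, and it is in $L^2$ by Lemma \ref{formal}. Formally, $\mathcal E(a)=\int|F_a|^2-\chi|F_0|^2$, with the term linear in $b$ integrated by parts. We use $\sigma$ to identify $a$ with $A_0+b$ on $U$. Note that $\iota_{\partial_y}f=\partial_yb$.

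\begin{proposition}\label{coercive}
If $y_0$ is small enough, then there is a constant $C$ such that every $a\in\mathcal A_\eta$ satisfies
\[
\mathcal N(a):=\int_U|f|^2+\int_{X\setminus U}|F_a|^2\le4\mathcal E(a)+C,\qquad\int_U|b|^2\le C\mathcal N(a).
\]
\end{proposition}
\begin{proof}
The second inequality is Lemma \ref{hardy}. On $U$ we have $|F_a|^2\ge\frac12|f|^2-|F_0|^2$, and $(1-\chi)|F_0|^2$ is integrable. Hence the first two terms of $\mathcal E$ add up to at least $\frac12\mathcal N-C$. Since $|F_0|\le Cy_0^2$ on $U$, and the constant in Lemma \ref{hardy} does not grow as $y_0$ decreases, we can choose $y_0$ so that
\[
2\int_U\chi|\ip{F_0}{b\wedge b}|\le\tfrac18\mathcal N.
\]
The last term of $\mathcal E$ is at most $C\mathcal N^{1/2}\le\frac18\mathcal N+C'$ in absolute value.
\end{proof}

We fix such a $y_0$ from now on.

\subsection{Existence of a minimizer}\label{existence}

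\begin{proposition}\label{exists}
The functional $\mathcal E$ attains its minimum on $\mathcal A_\eta$. Any element at which it does so is a minimizing weak connection on $X$.
\end{proposition}
\begin{proof}
We first check that $\mathcal A_\eta$ is not empty. Let $\sigma$ be the section of $P\to Y$ from Lemma \ref{section}, and let $d=y_0d_Z/4$. Then $\alpha=\sigma^*A_0$ is tangential and $|\alpha|_{\bar g}\le C/d$. Let $a=\varphi\alpha$ with $\varphi=\Theta((y_0/2-y)/d)$, extended by zero to $X$. The function $\varphi$ varies only on a layer of thickness $d$, which lies in a compact part of $X$. On this layer $|d\varphi|\le C/d$, and $|F_a|\le C/d^2$ by \eqref{path}. Since $\int_Yd^{-3}<\infty$, we have $a\in\mathcal A_\eta$.

Now take a minimizing sequence. By Proposition \ref{coercive}, the energies are locally bounded, and $b_i$ and $f_i$ are bounded in $L^2(U)$. Apply Proposition \ref{closure}, absorbing the gauge transformations into the sections $\sigma_i$. In local trivializations $d\sigma_i=\sigma_ia_i-(A_0+b_i)\sigma_i$, so the $\sigma_i$ are bounded in $W^{1,2}_\loc$. After passing to a subsequence, $\sigma_i\to\sigma$ almost everywhere and $b_i\rightharpoonup b$ in $L^2(U)$. In the limit, $a=\sigma^*(A_0+b)$. Since $F_{A_0+b_i}=\sigma_iF_{a_i}\sigma_i^{-1}$, we also have $f_i\rightharpoonup f$ in $L^2(U)$. Thus $a\in\mathcal A_\eta$.

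The first two terms of $\mathcal E$ are weakly lower semicontinuous, and the last is weakly continuous. The forms $b_i\wedge b_i=f_i-d_{A_0}b_i$ converge to $b\wedge b$ in distributions and are bounded in $L^1(U)$. Since $\chi F_0$ is smooth and tends to zero at infinity, the third term converges as well. Hence $a$ minimizes $\mathcal E$.

Finally, let $c$ be a weak connection that equals $a$ outside a compact set $K$. By Lemma \ref{temporal}, on $U$ we can write $c$ in a new gauge as $A_0+b'$, with $b'$ tangential and equal to $b$ for small $y$. Integrating $\partial_yb'$ shows that $b'\in L^2(U)$, so $c\in\mathcal A_\eta$. The form $\chi(b'-b)$ has compact support in $U$. We may therefore undo the integration by parts, and obtain $\mathcal E(c)-\mathcal E(a)=E(c;K)-E(a;K)$.
\end{proof}

\subsection{Regularity at infinity}\label{decay}

Let $a$ minimize $\mathcal E$. Balls of a fixed small radius in $X$ have uniformly controlled geometry. The energy of $a$ on such a ball tends to zero as the ball approaches $Y$, because $f\in L^2$ and $|F_0|\le Cy^2$. Let
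\[
D(p,r)=\int_{Q_r(p)}|f|^2.
\]
By Proposition \ref{epsreg}, all points $(p,y)$ with $y$ small are regular, and
\begin{equation}\label{pointwise}
|F_a|(p,y)\le Cy^2+CD(p,2y)^{1/2}.
\end{equation}
The right side tends to zero uniformly, but so far at no definite rate. We obtain a rate by localizing the convexity argument.

\begin{lemma}\label{local}
For small $r$, we have $D(p,r)\le C\int_{Q_{2r}(p)}(y/r)|f|^2+Cr^{2n-4}$.
\end{lemma}
\begin{proof}
Let $\zeta$ be a cutoff that equals $1$ on $Q_r(p)$, vanishes outside $Q_{2r}(p)$, is nonincreasing in $y$, and satisfies $|d\zeta|\le Cy/r$. Let $\psi_t(y)$ vanish for $y<t$ and equal $1$ for $y>2t$, with $|d\psi_t|\le C$. The form $\omega=\zeta^2\psi_tb$ is in $L^2$, has compact support, and has $d_a\omega\in L^1$. Since $a$ is smooth in suitable local gauges, we have
\[
\int\ip{F_a}{d_a\omega}=0,\qquad\int\ip{F_0}{d_{A_0}\omega}=\int\ip J\omega.
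\]
Subtract these equations, using $d_ab=f+b\wedge b$ and $d_{A_0}b=f-b\wedge b$. The term containing $d\psi_t$ is at most $C\int_{\{y<2t\}}|f||b|$, which tends to zero with $t$. We are left with
\[
\int\zeta^2|f|^2=-\int\zeta^2\ip{F_a+F_0}{b\wedge b}-\int\ip f{d(\zeta^2)\wedge b}-\int\zeta^2\ip Jb.
\]
Lemma \ref{hardy} gives $\int\zeta^2|b|^2\le C\int\zeta^2|f|^2$. By \eqref{pointwise}, we can absorb the first term on the right when $r$ is small. Applying Young's inequality to the other two, we obtain
\[
\int\zeta^2|f|^2\le C\int_{Q_{2r}(p)}\big((y/r)^2|b|^2+|J|^2\big).
\]
Now use $(y/r)^2\le2y/r$, Lemma \ref{hardy} with $k=1$, and Lemma \ref{formal}.
\end{proof}

Next, we treat the linear problem on the upper half-space with its hyperbolic metric.

\begin{lemma}\label{linear}
Let $\beta\in L^2(Q_1)$ be tangential, and let $f=d\beta$ satisfy $d^*f=0$ and $\|f\|_{L^2(Q_1)}\le1$. Then $\int_{Q_\theta}|f|^2\le C(n)\theta^{n+1}$ for $\theta\le\frac14$.
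\end{lemma}
\begin{proof}
The form $f$ is harmonic, so it is smooth for $y>0$. We first bound its derivatives in $x$. Mollify $\beta$ and $f$ in $x$, so that all of their $x$-derivatives are in $L^2$ on a slightly smaller cylinder. The form $\omega=\iota_{\partial_{x_j}}f$ satisfies $d\omega=\partial_{x_j}f$, and $d^*d\omega=0$. Test this equation against $\zeta^2\psi_t\omega$, with cutoffs as above. The term containing $d\psi_t$ involves only the tangential part of $\omega$. This part consists of $x$-derivatives of $\beta$ and so is in $L^2$. Hence the term tends to zero with $t$. Since $|d\zeta|\le Cy$ and $|\omega|\le|f|/y$, we obtain
\[
\int\zeta^2|\partial_{x_j}f|^2\le C\int|f|^2,
\]
uniformly in the mollification. Iterating, and applying the Sobolev inequality in $x$, we get in Euclidean norms
\[
\int_0^{1/2}y^{4-n}\sup_{|x|<1/2}|\partial_x^kf|^2\,dy\le C_k\qquad\text{for all }k.
\]

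Write $f=dy\wedge v+w$ with $v$ and $w$ tangential. Then $\beta=\int_0^yv$ and $w=d_x\beta$. By the Cauchy--Schwarz inequality, $|w|+|\partial_xw|\le Cy^{(n-3)/2}$. The equation $d^*f=0$ gives
\[
|\partial_y(y^{4-n}v)|\le Cy^{4-n}|\partial_xw|\le Cy^{(5-n)/2}.
\]
Integrate down from a level in $(\frac14,\frac12)$ on which $|v|\le C$. Since $n\ge5$, we find $|v|\le Cy^{(n-3)/2}$ for $y\le\frac14$. The hyperbolic energy of $f$ on $Q_\theta$ is therefore at most $C\theta^{n-1}\int_0^\theta y\,dy$.
\end{proof}

\begin{proposition}\label{boundary}
Near $Y$, we have $|F_a|_{\bar g}\le C$ and $|b|_{\bar g}\le Cy$.
\end{proposition}
\begin{proof}
We claim that there are $\theta\in(0,1)$ and $K,r_0>0$ such that
\begin{equation}\label{step}
D(p,\theta r)\le\theta^4D(p,r)\qquad\text{whenever }r\le r_0\text{ and }D(p,r)\ge Kr^4.
\end{equation}
Fix $\theta\le\frac18$, to be chosen below, and suppose that no $K$ and $r_0$ work. Then there are counterexamples with $r_i\to0$ and $D_i/r_i^4\to\infty$, where $D_i=D(p_i,r_i)\to0$. Trivialize $P$ near $p_i$, and rescale $Q_{r_i}(p_i)$ to $Q_1$. The metrics converge to the hyperbolic metric. Locally in $Q_1$, both $A_0$ and $D_i^{-1/2}F_0$ tend to zero.

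By Lemma \ref{hardy}, along a subsequence $D_i^{-1/2}b$ and $D_i^{-1/2}f$ converge weakly in $L^2$ to forms $\beta$ and $f_\infty$. In particular $a=A_0+b$ tends to zero in $L^2_\loc$. The nonlinear terms drop out in the limit, so $f_\infty=d\beta$ and $d^*f_\infty=0$. By Proposition \ref{epsreg}, the forms $D_i^{-1/2}F_a$ are locally uniformly bounded. By the Bianchi and Yang--Mills equations and Lemma \ref{elliptic}, they converge in $L^1_\loc$, and hence in $L^2_\loc$. Thus $D_i^{-1/2}f\to f_\infty$ in $L^2_\loc(Q_1)$.

In the rescaled coordinates, the region $y<t$ contributes at most $t$ to $D_i^{-1}\int y|f|^2$. So we can pass to the limit in Lemma \ref{local}. Together with Lemma \ref{linear}, this gives
\[
\limsup\frac{D(p_i,\theta r_i)}{D_i}\le C\int_{Q_{2\theta}}\frac y\theta|f_\infty|^2\le C\theta^{n+1},
\]
with $C$ independent of $\theta$. For small $\theta$ this is less than $\theta^4$, which proves \eqref{step}.

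If instead $D(p,r)<Kr^4$, then $D(p,\theta r)\le K\theta^{-4}(\theta r)^4$. By induction, $D(p,r)\le Cr^4$ uniformly in $p$. Now \eqref{pointwise} gives $|F_a|\le Cy^2$, that is, $|F_a|_{\bar g}\le C$. Integrating $\partial_yb=\iota_{\partial_y}f$ from $y=0$ gives the bound on $b$.
\end{proof}

\subsection{The main results}\label{results}

\begin{theorem}\label{main}
Let $(X,g)$ be an asymptotically hyperbolic manifold of dimension $n\ge5$ with conformal boundary $Y$, and let $G$ be a compact, connected, simply connected Lie group. Let $\eta$ be any smooth connection on any principal $G$-bundle $P\to Y$. Then there are a compact set $\Sigma\subset X$, an extension of $P$ to $\bar X\setminus\Sigma$, and a connection $A$ on this extension, such that:
\begin{enumerate}
\item $A$ is a smooth Yang--Mills connection on $X\setminus\Sigma$.
\item $\Sigma$ has Hausdorff dimension at most $n-5$, and is finite if $n=5$.
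\item $A$ is continuous up to $Y$ with boundary value $\eta$. Near $Y$, we have $|A-\eta|_{\bar g}\le Cy$ and $|F_A|_{\bar g}\le C$.
\item $A$ is represented by a minimizing weak connection on $X$, which minimizes the renormalized energy on $\mathcal A_\eta$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $a$ be given by Proposition \ref{exists}, and let $\Sigma$ be its singular set. Points near $Y$ are regular, so $\Sigma$ is compact, and (2) follows from Proposition \ref{dimension}. A gauge transformation between two smooth forms $a'$ and $a''$ satisfies $du=ua''-a'u$, and so is smooth. The smooth local representatives of $a$ therefore define a smooth bundle $P'\to X\setminus\Sigma$ with a Yang--Mills connection $A$.

Near $Y$, the section $\sigma$ defines an isomorphism $\Phi\colon P\to P'$ with $\Phi^*A=A_0+b$. Let $\nabla$ be the covariant derivative induced by $A_0$ and $A$. By Proposition \ref{boundary}, $|\nabla\Phi|_{\bar g}\le Cy$, so $\Phi$ is locally Lipschitz. Mollify it using a locally finite partition of unity and sufficiently small scales, and project fiberwise to the nearest isomorphism of $G$-bundles. This gives an isomorphism that is smooth for $y>0$ and satisfies the same bound with a larger constant. We use it to extend $P'$ over $Y$. Since $A_0-\eta=O(y^2)$, we obtain (3).
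\end{proof}

If $P$ does not extend over $\bar X$, then $\Sigma$ cannot be empty. For example, this happens on $\mathbb H^5$ for every nontrivial $SU(2)$-bundle over $S^4$. Nevertheless, however large the data, the solutions remain bounded in the interior.

\begin{theorem}\label{bound}
For each compact set $K\subset X$, there is a constant $C$, depending only on $(X,g)$, $K$, and $G$, such that every connection as in Theorem \ref{main} satisfies $\int_K|F_A|^2\le C$, for all $P$ and $\eta$. On $\mathbb H^n$, the energy on every unit ball is at most $C(n,G)$.
\end{theorem}
\begin{proof}
Cover $K$ by small coordinate balls and apply Theorem \ref{universal}. The last claim follows because $\mathbb H^n$ is homogeneous.
\end{proof}

\section{Gauge fixing}\label{gauge}

In this section, we prove Theorem \ref{fixing} and Proposition \ref{closure}. Section \ref{projection} constructs an equivariant map from a space of matrices to $G$. In Section \ref{frames}, we build approximate frames at every scale by averaging parallel transport. In Section \ref{random}, we take a random combination of these frames and apply the map to it. For a matrix-valued function $s$, we write $\nabla_as=ds+as$. Thus $|a^u|=|\nabla_au|$ for a gauge transformation $u$.

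\subsection{An equivariant projection}\label{projection}

Let $\mathbb M$ be the space of complex $N\times(N+1)$ matrices, on which $G$ acts from the left.

\begin{lemma}\label{proj}
There are a $G$-invariant Lipschitz function $\delta\colon\mathbb M\to[0,1]$ and a locally Lipschitz equivariant map $R\colon\{\delta>0\}\to G$ with $|\nabla R|\lesssim1/\delta$, such that $\int\delta^{-p}e^{-c|w|^2}dw<\infty$ for all $p<4$ and $c>0$.
\end{lemma}
\begin{proof}
The group $G$ acts freely on the Stiefel manifold $\mathrm{St}=\{w:ww^*=I\}$. Let $\sigma$ and $Z$ be given by Lemma \ref{section} for the bundle $\mathrm{St}\to\mathrm{St}/G$. Let $\lambda(w)$ be the least singular value of $w$. The polar factor $\pi(w)=(ww^*)^{-1/2}w$ is equivariant, and $|\nabla\pi|\lesssim1/\lambda$. Define $R$ and $\delta$ by
\[
\pi(w)=R(w)\,\sigma([\pi(w)]),\qquad\delta(w)=\min(1,\lambda(w))\,d_Z([\pi(w)]),
\]
with $\delta=0$ where $\lambda=0$. The gradient bounds follow from the chain rule.

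For Gaussian $w$, the factor $\pi(w)$ is uniformly distributed and independent of $\lambda(w)$. Moreover, $\lambda^{-2}\le\operatorname{tr}(ww^*)^{-1}$, which is the sum of the inverse squared distances from each row to the span of the others. Each such distance is the length of a Gaussian vector in $\mathbb C^2=\R^4$. Hence both factors of $\delta^{-p}$ are integrable for $p<4$.
\end{proof}

Suppose that $s\in W^{1,2}$ is $\mathbb M$-valued, that $\delta(s)>0$ almost everywhere, and that $|\nabla_as|/\delta(s)\in L^2$. Then $u=R(s)$ is a gauge transformation, and
\begin{equation}\label{chain}
|a^u|\lesssim|\nabla_as|/\delta(s),\qquad|\nabla(\delta(s))|\lesssim|\nabla_as|.
\end{equation}
Indeed, in a parallel frame along almost every coordinate line, these are instances of the ordinary chain rule. We apply it to $\delta$ and to the equivariant Lipschitz maps $\min(1,\delta/t)R$, and let $t\to0$.

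\subsection{Averaged frames}\label{frames}

Let $a$ be as in Theorem \ref{fixing}, and extend $|F_a|$ by zero. Let $\mu$ be its Hardy--Littlewood maximal function, so that $\int\mu^2\lesssim\Lambda$. Let $\vartheta(t)=\Theta(2-t)$ and $r_j=2^{-j}$, and set
\[
v_j(x)=r_j^{2-n}\int\vartheta\Big(\frac{|z-x|}{2r_j}\Big)^4|F_a|(z)\,dz,\qquad V_k=\sum_{j\ge k}v_j,\qquad W_k=\sum_{j\ge k}\frac{v_j}{r_j}.
\]
Note that $V_0\le W_0\le W$. We have the following form of Hedberg's inequality \cite{Hed}:
\begin{equation}\label{hedberg}
V_k\lesssim r_k^2\mu,\qquad W_k+|\nabla V_k|\lesssim(V_k\mu)^{1/2}.
\end{equation}
The first bound follows from $v_j\lesssim r_j^2\mu$. For the second, H\"older's inequality gives
\[
v_j/r_j+|\nabla v_j|\lesssim r_j^{-1}v_j^{3/4}(r_j^2\mu)^{1/4}.
\]
Sum over $j\ge k$, using $v_j\lesssim r_j^2\mu$ when $r_j^2\le V_k/\mu$, and $v_j\le V_k$ otherwise.

\begin{lemma}\label{frame}
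For each ball $B\subset B_3$ of radius $r_k$, there is an $N\times N$ matrix-valued function $s_B\in W^{1,2}(B)$, of operator norm at most $1$, with $\dist(s_B,G)\lesssim V_k$ and $|\nabla_as_B|\lesssim W_k$.
\end{lemma}
\begin{proof}
For almost every pair $x,z\in B$, parallel transport $T(x,z)\in G$ along the segment from $z$ to $x$ is defined. For smooth $a$, we have the classical estimates
\begin{align}
|T(x,z)T(z,z')-T(x,z')|&\lesssim\int_{\Delta(x,z,z')}|F_a|,\label{stokes}\\
|\nabla_aT(\cdot,z)|(x)&\lesssim|x-z|\int_0^1|F_a|(x+t(z-x))\,dt,\label{radial}
\end{align}
where $\Delta$ denotes the triangle with the given vertices. Under mollification of $a$, the transports converge in $L^1(B\times B)$ and the curvatures converge in $L^1(B)$. Hence, for weak $a$, \eqref{stokes} holds for almost every triple, and \eqref{radial} holds after integration in $z$ against a bounded function.

Let $I(x,t)$ be the average of $|F_a|$ over the ball $x+t(B-x)$. For $2^{-i-1}<t\le2^{-i}$, this ball lies in $B_{2r_{k+i}}(x)$, so $I(x,t)\lesssim r_{k+i}^{-2}v_{k+i}(x)$. The average over $z\in B$ of the right side of \eqref{radial} is thus at most
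\[
Cr_k\int_0^1I(x,t)\,dt\lesssim W_k(x).
\]
If $z$ and $z'$ are uniform in $B$, then any fixed convex combination of them has density at most $2^n/|B|$. So the average over $z,z'$ of the right side of \eqref{stokes} is at most
\[
Cr_k^2\int_0^1tI(x,t)\,dt\lesssim V_k(x).
\]
In the same way, the average over all three vertices is at most $Cr_k^2\avg_B|F_a|$.

Choose $q\in B$ such that \eqref{stokes} holds for almost all triangles with vertex $q$, and such that the average of its right side over these triangles is at most $2Cr_k^2\avg_B|F_a|$. This quantity is $\lesssim v_k(x)$ for every $x\in B$. Set
\[
s_B(x)=\avg_{z\in B}T(x,z)T(z,q).
\]
The gradient bound follows from \eqref{radial}. Applying \eqref{stokes} to the triangles $(x,z,z')$ and $(q,z,z')$, we see that the values of the integrand at $z$ and $z'$ differ on average by at most $CV_k(x)$. These values lie in $G$, which gives the bound on $\dist(s_B,G)$.
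\end{proof}

\subsection{Random gauges}\label{random}

Let $\varepsilon>0$ be a small constant depending only on $n$ and $G$. On $B_1$, define
\[
\varphi_k=\vartheta(V_k/\varepsilon)^{16},\qquad\rho_0=\Big(\sum_{k\ge0}r_k^4\varphi_k^2\Big)^{1/4},\qquad\lambda_k=\frac{r_k^2\varphi_k}{\rho_0^2},\qquad m_0^2=\rho_0^{-1/4}(1+\mu).
\]
By \eqref{hedberg}, $\varphi_k=1$ as soon as $r_k^2\mu$ is small. Hence
\begin{equation}\label{scale}
(1+\mu)^{-1/2}\lesssim\rho_0\le2,\qquad\rho_0^{-2}\lesssim1+\mu\lesssim m_0^2\lesssim(1+\mu)^{9/8}.
\end{equation}
In particular $m_0\in L^3$.

\begin{lemma}\label{gaussian}
We have $\rho_0\in W^{1,2}$ and $|\nabla\rho_0|\lesssim\rho_0m_0$. There is also a centered Gaussian random element $\Xi$ of $W^{1,2}(B_1;\mathbb M)$ such that, for almost every $x$, the columns of $\Xi(x)$ are independent with covariance between $\frac12I$ and $I$, and $\Ex|\nabla_a\Xi|^2\lesssim m_0^2$.
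\end{lemma}
\begin{proof}
By \eqref{hedberg}, $|\nabla\varphi_k|\lesssim\varphi_k^{15/16}\mu^{1/2}$. Since $r_k^2\varphi_k\le\rho_0^2$, we get
\[
\sum_kr_k^4|\nabla\varphi_k|^2\lesssim\mu\sum_kr_k^{1/4}(r_k^2\varphi_k)^{15/8}\lesssim\rho_0^{15/4}\mu\le\rho_0^4m_0^2.
\]
This gives $|\nabla\rho_0|\lesssim\rho_0m_0$ and $\sum|\nabla\lambda_k|^2\lesssim m_0^2$. Truncating $\rho_0$ from below and passing to the limit shows that these functions lie in $W^{1,2}$. Moreover,
\[
\sum_k\lambda_k^2=1,\qquad\sum_k\lambda_k^2r_k^{-2}\le\rho_0^{-4}\sum_k\min(r_k^2,\rho_0^4r_k^{-2})\lesssim\rho_0^{-2}\lesssim m_0^2.
\]

For each $k$, cover $B_1$ by balls $B$ of radius $r_k$ with bounded overlap. Choose Lipschitz functions $\zeta_B$ supported in these balls, with $\sum\zeta_B^2=1$ and $\sum|\nabla\zeta_B|^2\lesssim r_k^{-2}$ on $B_1$. Let $c_B\in\mathbb M$ be independent standard complex Gaussian matrices, and set
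\[
\Xi=\sum_k\lambda_k\sum_B\zeta_Bs_Bc_B.
\]
Each column has covariance $\sum_k\lambda_k^2\sum_B\zeta_B^2s_Bs_B^*$. Where $\lambda_k\ne0$ we have $V_k<2\varepsilon$. There, Lemma \ref{frame} and \eqref{hedberg} give $\frac12I\le s_Bs_B^*\le I$ and $|\nabla_as_B|^2\lesssim\mu$. By independence,
\[
\Ex|\nabla_a\Xi|^2\lesssim\sum_k\big(|\nabla\lambda_k|^2+\lambda_k^2r_k^{-2}+\lambda_k^2\mu\big)\lesssim m_0^2.
\]
The same estimate shows that the series converges in $W^{1,2}$ in mean square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixing}]
Fix $w_0\in\mathbb M$ with $\delta(w_0)>0$. Fix $c_1>0$ such that $\delta\ge\frac12\delta(w_0)$ within distance $c_1$ of the orbit $Gw_0$. Choose $\varepsilon$ so small that $s_{B_1}w_0$ lies within $c_1/4$ of this orbit wherever $\varphi_0>0$. Set
\[
s=\varphi_0s_{B_1}w_0+(1-\varphi_0)\Xi,\qquad\alpha=a^{R(s)},\qquad\rho=\tfrac12\rho_0\delta(s).
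\]

We claim that $\Ex\,\delta(s(x))^{-p}\le C_p$ for $p<4$, uniformly in $x$. Let $t=1-\varphi_0(x)$. If $t$ exceeds a small fixed constant, then the law of $s(x)$ has density at most $Ce^{-c|w|^2}$, and Lemma \ref{proj} applies. Otherwise, the mean of $s(x)$ lies within $c_1/2$ of the orbit. At distance more than $c_1$ from the orbit, the density is then at most
\[
Ct^{-\dim\mathbb M}\exp\big(-|w-\Ex s(x)|^2/t^2\big)\le C'e^{-c|w|^2}.
\]
Closer to the orbit, $\delta$ is bounded below. This proves the claim.

By Lemma \ref{gaussian} and the comparability of Gaussian moments, $\Ex|\nabla_as|^p\le C_pm_0^p$ for every $p\ge1$. By H\"older's inequality and the claim, \eqref{chain} applies almost surely. Together with \eqref{scale}, it gives
\[
m\lesssim\frac{m_0+|\nabla_as|}{\delta(s)}.
\]
Using H\"older's inequality again, we obtain
\begin{equation}\label{moments}
\Ex\,m^2\lesssim(1+\mu)^{9/8},\qquad\Ex\,m^3\lesssim(1+\mu)^{27/16},\qquad\Ex\,\rho^{1/2}m^4\lesssim\rho_0^{1/2}m_0^4=(1+\mu)^2.
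\end{equation}
In the last estimate, $\delta(s)$ appears with the exponent $-7/2$, which is within the allowed range.

On the set $\{V_0>\varepsilon\}$, we have $1+\mu\lesssim\mu$ by \eqref{hedberg}. On the set $\{V_0\le\varepsilon\}$, we have $\varphi_0=1$ and $s=s_{B_1}w_0$. There, $\rho\ge\kappa_0:=\frac14\delta(w_0)$, and
\[
|\alpha|\lesssim W_0\lesssim(V_0\mu)^{1/2}
\]
almost everywhere. This proves (4) with $\varepsilon_1=\varepsilon$. Combining the two cases, and using $V_0\lesssim\mu$, we get
\[
\Ex\big(\rho^{1/2}|\alpha|^4+1_{\{\rho<\kappa_0\}}\rho^{1/2}m^4\big)\lesssim\mu^2,\qquad\Ex|\alpha|^2\lesssim\min(1,V_0)^{7/8}\mu^{9/8},\qquad\Ex|\alpha|^3\lesssim1+\mu^2.
\]
Integrate over $B_1$. By Markov's inequality, there is a sample for which all three integrals are at most four times their expectations. For this sample, (1) and (3) hold, and
\[
\int|\alpha|^2\lesssim\Lambda^{9/16}\Big(\int_{B_1}\min(1,V_0)^2\Big)^{7/16}.
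\]
Finally, $\|v_j\|_{L^2}\lesssim\min(r_j^2\|F_a\|_{L^2},r_j^{2-n/2}\|F_a\|_{L^1})$. Hence $\|V_0\|_{L^2}^2\lesssim\Lambda$, and $\|V_0\|_{L^2}^2\le\theta\Lambda+C_\theta\|F_a\|_{L^1}^2$ for every $\theta>0$. Claim (2) now follows from Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closure}]
Choose a locally finite family of relatively compact coordinate balls, each modeled on $B_5$, whose unit balls $B^{(j)}$, $j\ge1$, cover the manifold. Choose Lipschitz functions $\chi_j$ supported in $B^{(j)}$ with $\sum\chi_j^2=1$. Given $a_i$, let $\Xi_j$ be independent sections from Lemma \ref{gaussian} in these charts, and let $s=\sum\chi_j\Xi_j$. The columns of $s$ again have covariance between $\frac12I$ and $I$. As in \eqref{moments}, the form $\alpha_i=a_i^{R(s)}$ satisfies $\Ex\int_{B^{(j)}}|\alpha_i|^3\le C_j$, uniformly in $i$. Choose a sample with $\int_{B^{(j)}}|\alpha_i|^3\le2^{j+1}C_j$ for all $j$. After passing to a subsequence, $\alpha_i\rightharpoonup a$ in $L^3_\loc$, and the curvatures converge weakly in $L^2_\loc$.

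It remains to show that $\alpha_i\wedge\alpha_i\to a\wedge a$ in distributions. This is a div--curl argument. The forms $d\alpha_i$ are bounded in $L^{3/2}_\loc$. Applying the Hodge decomposition on $\R^n$ to a cutoff of $\alpha_i$, we can write locally $\alpha_i=d\xi_i+\beta_i$, with $\xi_i$ bounded in $W^{1,3}$ and $\beta_i$ bounded in $L^3\cap W^{1,3/2}$. Along a subsequence, $\xi_i$ converges strongly in $L^3$ and $\beta_i$ converges strongly in $L^2$. Since $d\xi_i\wedge d\xi_i=d(\xi_i\,d\xi_i)$, every term of $\alpha_i\wedge\alpha_i$ converges to the expected limit.
\end{proof}

\end{document}
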